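\documentclass{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title{The entropy gain of Gaussian channels\\ at fixed input entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for an arbitrary multimode Bosonic Gaussian channel, the infimum of the entropy gain over all states of a given entropy equals the infimum over Gaussian states of that entropy. Neither gauge covariance nor finite energy is assumed. For a state of finite energy we prove more: there is a single Gaussian state, with the same entropy and no larger covariance matrix, whose entropy gain is no larger in all Gaussian channels at once. This simultaneous statement can fail at infinite energy. As a consequence we obtain the entropy photon-number inequality for attenuating and amplifying mixing of any number of independent states of finite entropy.
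\end{abstract}

\section{Introduction}

Let $H(\rho)$ be the von Neumann entropy, with natural logarithms. The \textit{entropy gain} of a channel $\Phi$ on a state of finite entropy is $H(\Phi[\rho])-H(\rho)$. Holevo \cite{hol} showed that for a Gaussian channel with invertible matrix $K$ its infimum $G(\Phi)$ is $\log|\det K|$, a value approached by Gaussian states whose entropy tends to infinity. He also showed, under nondegeneracy conditions, that the gain does not increase when $\rho$ is replaced by the Gaussian state with the same first and second moments. That replacement raises the input entropy, so neither result determines the finer quantity
\begin{equation}\label{GS}
G(\Phi;S)=\inf_{\rho:\,H(\rho)=S}\bigl(H(\Phi[\rho])-H(\rho)\bigr),\qquad 0\le S<\infty .
\end{equation}
The assertion that Gaussian states suffice in (\ref{GS}) is the constrained minimum output entropy conjecture, originally posed for the attenuator; see \cite{ges,survey}. The main known cases are:
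\begin{enumerate}
\item one-mode gauge-covariant channels \cite{dtg}, and tensor powers of those which break entanglement \cite{dp};
\item for inputs of finite energy, tensor powers of the thermal attenuator, by OpenAI's proof of the entropy photon-number inequality for a beam splitter \cite{oai}, and of the additive noise channel \cite{bm};
\item the value $S=0$, for gauge-covariant channels \cite{ghg} and, for inputs of finite energy, for all Gaussian channels, as follows from the work of Gao and Adesso \cite{ga} (see \cite{ga2} for R\'enyi entropies).
\end{enumerate}

Here we prove the conjecture for every Gaussian channel and every $S$, with no condition on the energy (Proposition \ref{P3}). It follows from a stronger fact. Each state of finite energy can be replaced by one Gaussian state of the same entropy so that the output entropy does not increase in \textit{any} Gaussian channel (Proposition \ref{P2}). Since partial traces are Gaussian channels, this replacement preserves independence of subsystems. The entropy photon-number inequality then follows for any number of inputs, for amplifiers as well as beam splitters, and for states of infinite energy (Proposition \ref{P4}).

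The main tool is a sharp inequality of Brascamp--Lieb type for the relative entropies at the outputs of several channels (Proposition \ref{P1}). For a single output, obtained by a Gaussian unitary and a partial trace, it is Proposition 2 of \cite{ga}, which is the closest earlier result. Bosonic inequalities with several outputs were studied in \cite{bsw,dt}, and Gaussian comparisons for classical entropies in \cite{ac}. Our proof of Proposition \ref{P1} adapts the method of \cite{oai}, also used in \cite{ga}: the second variation at a minimizer is combined with an interpolation theorem for quadratic forms. The new steps are the treatment of several outputs, the construction of a Gaussian state common to all channels, and the removal of the energy condition.

\section{An inequality for the relative entropy}

Let $R=(R_1,\dots,R_{2s})$ be the canonical variables of $s$ modes, $[R_a,R_b]=i\Delta_{ab}$, with $\Delta$ in the canonical form. Put $W(z)=\exp(iRz)$ and $\phi_\rho(z)=\Tr\rho W(z)$. Expectations of positive unbounded operators take values in $[0,+\infty]$, as in \cite{hol}. The \textit{energy} of $\rho$ is $\Tr\rho RR^\top$. The states of energy at most $E$ form a compact set in the trace norm, on which the entropy is continuous and is $O(\log E)$ for large $E$. For these facts and for the Gaussian formalism see \cite{book}. The trace of a numerical matrix is denoted by $\Sp$.

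A \textit{covariance matrix} is a real symmetric matrix $\alpha\ge\frac i2\Delta$. It is \textit{nondegenerate} if the inequality is strict. Let $\sigma_\alpha$ be the corresponding Gaussian state with zero mean, $\alpha_j\ge\frac12$ the symplectic eigenvalues, and $g(x)=(x+1)\log(x+1)-x\log x$. The normal mode decomposition gives
\begin{equation}\label{ent}
H(\alpha):=H(\sigma_\alpha)=\sum_{j=1}^s g(\alpha_j-\tfrac12)=s+\frac12\int_{-1/2}^{1/2}\log\det(\alpha+it\Delta)\,dt .
\end{equation}
Thus $H(\alpha)$ is continuous, increasing and strictly concave. For nondegenerate $\alpha$ the state $\sigma_\alpha$ is proportional to $\exp(-\frac12RhR^\top)$, where
\begin{equation}\label{h}
h=h(\alpha)=\int_{-1/2}^{1/2}(\alpha+it\Delta)^{-1}dt,\qquad dH(\alpha)=\tfrac12\Sp h\,d\alpha .
\end{equation}
The matrix $h$ is real and positive definite. For $\rho$ of finite energy the relative entropy is
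\begin{equation}\label{rel}
H(\rho\|\sigma_\alpha)=H(\alpha)-H(\rho)+\tfrac12\bigl(\Tr\rho RhR^\top-\Sp h\alpha\bigr).
\end{equation}

A Gaussian channel from $s$ modes to any finite number of modes is given by
\begin{equation}\label{ch}
\Phi^*(W'(z))=W(Kz)\exp(-\tfrac12z^\top\mu z),\qquad \mu\ge\pm\tfrac i2(\Delta'-K^\top\Delta K),
\end{equation}
where primes refer to the output. We omit a constant displacement, which changes no entropy. The channel sends $\alpha$ to $K^\top\alpha K+\mu$. We call it \textit{noisy} if the inequality in (\ref{ch}) is strict.

Introduce the column of operators $D=(i\Delta)^{-1}R^\top$, the unitaries $U_z=\exp(-z^\top D)$, and the displacements $T_z[\rho]=U_z\rho U_z^*$. Then $T_z$ shifts the mean by $z$, and $\Phi T_z=T_{K^\top z}\Phi$. Let $\mathcal N_\delta$ be the average of $T_z$ over the centered normal distribution with covariance $\delta I$. A noisy channel is a Gaussian channel followed by some $\mathcal N_\delta$ with $\delta>0$. Each of its output states $\tau$ is therefore faithful, by irreducibility of the Weyl system. Moreover,
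\begin{equation}\label{shift}
H(T_z[\tau]\|\tau)\le|z|^2/(2\delta),
\end{equation}
by monotonicity of the relative entropy applied to two normal distributions.

We need two lemmas, both proved in the Appendix. Denote the logarithmic mean by $L(a,b)=(a-b)/(\log a-\log b)$, with $L(a,a)=a$. The first lemma is the dual form of the four-weight interpolation theorem of \cite[Section 3]{oai}.

\begin{lemma}\label{L1}
Let $V$ be a complex matrix with disjoint countable sets of row indices $\nu$ and column indices $\kappa$. Call a positive function $w$ on the union of these sets admissible if
\begin{equation}\label{adm}
\sum_\nu\frac{|(VX)_\nu|^2}{w(\nu)}\le\sum_\kappa\frac{|X_\kappa|^2}{w(\kappa)}
\end{equation}
for all finitely supported $X$. If $a,b,c,d$ are positive functions such that $aL(c,d)$, $bL(c,d)$, $cL(a,b)$ and $dL(a,b)$ are admissible, then $L(ac,bd)$ is admissible.
\end{lemma}

Given a faithful state $\tau=\sum_ip_i|e_i\rangle\langle e_i|$ of finite energy, we write $\ell_i=-\log p_i$ and $Y_{ij}=\langle e_i|Y|e_j\rangle$. For a column of operators, such as $D$ or $R^\top$, the matrix elements are vectors in $\mathbb C^{2s}$. An operator with finitely many nonzero matrix elements is called a \textit{finite matrix}.

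\begin{lemma}\label{L2}
Let $0\le Y\le\tau$. The series
\begin{equation*}
\Tr YR^\top=\sum_{i,j}(R^\top)_{ji}Y_{ij},\qquad d_\tau(Y):=\sum_{i,j}(\ell_i-\ell_j)D_{ji}Y_{ij}
\end{equation*}
converge absolutely. For each $z$, as the real parameter $t$ tends to $0$,
\begin{equation}\label{der}
\Tr T_{tz}[Y](-\log\tau)\ge\Tr Y(-\log\tau)+t\,z^\top d_\tau(Y)+o(|t|).
\end{equation}
If $\tau$ satisfies (\ref{shift}), then (\ref{der}) holds with equality, and
\begin{equation}\label{fisher}
\sum_{i,j}L(p_i,p_j)(\ell_i-\ell_j)^2|D_{ij}|^2<\infty .
\end{equation}
\end{lemma}

\begin{proposition}\label{P1}
Let $\Phi_1,\dots,\Phi_m$ be Gaussian channels with a common input and parameters $K_k,\mu_k$, and let $c_k>0$. Suppose that $\alpha$ and all $\alpha_k=K_k^\top\alpha K_k+\mu_k$ are nondegenerate, and put $h=h(\alpha)$, $h_k=h(\alpha_k)$. Then
\begin{equation}\label{BL}
\sum_kc_kH(\Phi_k[\omega]\|\Phi_k[\sigma_\alpha])\le H(\omega\|\sigma_\alpha)
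\end{equation}
for all states $\omega$ of finite energy if and only if
\begin{equation}\label{Q}
Q:=h-\sum_kc_kK_kh_kK_k^\top\ge0 .
\end{equation}
\end{proposition}

\textit{Proof.} By (\ref{rel}), the right side of (\ref{BL}) minus the left side is $F(\omega)-F(\sigma_\alpha)$, where
\begin{equation*}
F(\omega)=\tfrac12\Tr\omega RQR^\top+\sum_kc_kH(\Phi_k[\omega])-H(\omega).
\end{equation*}
The choice $\omega=T_z[\sigma_\alpha]$ shows that (\ref{Q}) is necessary.

For sufficiency we may assume that $Q>0$ and that all channels are noisy. Indeed, replace $c_k$ by $(1-\varepsilon)c_k$ and $\Phi_k$ by $\mathcal N_\delta\Phi_k$ with $\delta$ small. Then let $\delta\to0$ and $\varepsilon\to0$, using continuity of the entropy at bounded energy. Applying Gaussian unitaries at the input and at the outputs, we may also assume that $\alpha$ and all $\alpha_k$ are in the normal mode form. Then the positive definite matrices
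\begin{equation*}
A=\alpha+\tfrac i2\Delta,\qquad B=\alpha-\tfrac i2\Delta
\end{equation*}
commute, and $h^{-1}=L(A,B)$ by (\ref{h}). The same holds for the output matrices $A_k,B_k,h_k$. As the channels are noisy, $A_k>K_k^\top AK_k$ and $B_k>K_k^\top BK_k$. Hence for some $0<\theta<1$
\begin{equation}\label{theta}
K_kA_k^{-1}K_k^\top\le\theta A^{-1},\quad K_kB_k^{-1}K_k^\top\le\theta B^{-1},\quad\sum_kc_kK_kh_kK_k^\top\le\theta h .
\end{equation}

Since $Q>0$, the functional $F$ tends to infinity with the energy. It is lower semicontinuous at bounded energy, so it has a minimizer $\rho$. Displacements change only the first term of $F$, so $\rho$ has zero mean. We must show that $\rho=\sigma_\alpha$. Put $\rho_k=\Phi_k[\rho]$.

\textit{Step 1. The equation for the minimizer.} The functional
\begin{equation}\label{M}
\omega\mapsto\tfrac12\Tr\omega RQR^\top+\sum_kc_k\Tr\Phi_k[\omega](-\log\rho_k)
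\end{equation}
is an increasing limit of expectations of bounded positive operators, so on vectors it is a closed quadratic form. By (\ref{shift}) it is finite at every $T_z[\rho]$. Its domain thus contains all displacements of an eigenvector of $\rho$ with nonzero eigenvalue, and is dense. Therefore (\ref{M}) equals $\Tr\omega M$ for a selfadjoint operator $M\ge\frac12RQR^\top$. By the minimax principle, $\Tr e^{-\beta M}<\infty$ for all $\beta>0$. Put $Z=\Tr e^{-M}$ and $\hat\rho=e^{-M}/Z$. Whenever $\Tr\omega M<\infty$, and in particular for $\omega=\rho$ and $\omega=\hat\rho$,
\begin{equation*}
F(\omega)=H(\omega\|\hat\rho)-\sum_kc_kH(\Phi_k[\omega]\|\rho_k)-\log Z .
\end{equation*}
Now $F(\rho)\le F(\hat\rho)$ gives $H(\rho\|\hat\rho)\le0$. So $\rho=\hat\rho$ is faithful, $-\log\rho=M+\log Z$, and
\begin{equation}\label{own}
\sum_kc_kH(\Phi_k[\omega]\|\rho_k)\le H(\omega\|\rho)\qquad\text{if }\Tr\omega M<\infty .
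\end{equation}

Let $0\le Y\le\rho$ and evaluate (\ref{M}) at $T_{tz}[Y]$. By the equality case of Lemma \ref{L2} for the states $\rho_k$, the result is differentiable at $t=0$. By (\ref{der}) for $\rho$, used with both signs of $t$, the derivative must be $z^\top d_\rho(Y)$. Thus
\begin{equation}\label{EL}
d_\rho(Y)=Q\Tr YR^\top+\sum_kc_kK_k\,d_{\rho_k}(\Phi_k[Y]).
\end{equation}
By linearity this holds for all finite matrices in the eigenbasis of $\rho$.

\textit{Step 2. The second variation.} Let $p_i$ and $p_{ki}$ be the eigenvalues of $\rho$ and $\rho_k$. Matrix elements are taken in the respective eigenbases. Put $\tilde\Phi_k[X]=\Phi_k[X-\rho\Tr X]$. We claim that for every finite matrix $X$
\begin{align}
\sum_kc_k\sum_{i,j}\frac{|\tilde\Phi_k[X]_{ij}|^2}{L(p_{ki},p_{kj})}&\le\sum_{i,j}\frac{|X_{ij}|^2}{L(p_i,p_j)},\label{hess}\\
\sum_{i,j}\frac{|\tilde\Phi_k[X]_{ij}|^2}{p_{ki}}&\le\sum_{i,j}\frac{|X_{ij}|^2}{p_i}\qquad\text{for each }k.\label{schw}
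\end{align}
Put $Y=X-\rho\Tr X$. Replacing $X$ by $Y$ lowers both right sides by $|\Tr X|^2$, so it suffices to prove the bounds with $Y$ on the right.

Both sides of (\ref{hess}) split into the contributions of the Hermitian and anti-Hermitian parts of $X$, so let $X=X^*$. Apply (\ref{own}) to $\omega=\rho+tY$ with $t$ small. Consider the channels $\tau\mapsto\Pi\tau\Pi\oplus\Tr(I-\Pi)\tau$, where $\Pi$ projects onto finitely many eigenvectors of $\rho$ or of $\rho_k$. At the outputs they do not increase the relative entropy. At the input they preserve it once $X=\Pi X\Pi$. In finite dimensions, for a faithful state $\tau$ with eigenvalues $q_i$ and a traceless Hermitian $Y$,
\begin{equation*}
H(\tau+tY\|\tau)=\frac{t^2}2\sum_{i,j}\frac{|Y_{ij}|^2}{L(q_i,q_j)}+o(t^2).
\end{equation*}
Letting $t\to0$ and then increasing the output projections gives (\ref{hess}).

For (\ref{schw}), apply $\Phi_k$ entrywise to the positive block operator with rows $(\rho,Y)$ and $(Y^*,Y^*\rho^{-1}Y)$. The Schur complement gives
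\begin{equation*}
\Phi_k[Y]^*\,\Pi\rho_k^{-1}\,\Phi_k[Y]\le\Phi_k[Y^*\rho^{-1}Y].
\end{equation*}
Take the trace and let $\Pi\uparrow I$. Applying (\ref{schw}) to $X^*$ gives the same bound with denominators $p_{kj}$ and $p_j$.

\textit{Step 3. Interpolation.} For columns $X,X'$ of $2s$ operators define
\begin{equation*}
\langle X,X'\rangle=\sum_{i,j}(X_{ij})^*L(p_jA,p_iB)^{-1}X'_{ij},\qquad\|X\|^2=\langle X,X\rangle .
\end{equation*}
Define $\langle\cdot,\cdot\rangle_k$ in the same way from $\rho_k,A_k,B_k$. Let $V_kX=K_k^\top\tilde\Phi_k[X]$, where $\tilde\Phi_k$ acts on each entry of the column.

We apply Lemma \ref{L1} to the map $V=(\sqrt{c_k/\theta}\,V_k)_{k=1}^m$. We use common orthonormal eigenbases of $A,B$ and of $A_k,B_k$, so that these matrices become functions of the indices. Take $(a,b,c,d)=(A,B,p_j,p_i)$ at the input and $(A_k,B_k,p_{kj},p_{ki})$ at the $k$-th output.

The function $aL(c,d)$ is admissible by the first inequality in (\ref{theta}), followed by (\ref{hess}) for the entries of $A^{-1/2}X$. The same argument with $B$ applies to $bL(c,d)$. The functions $cL(a,b)$ and $dL(a,b)$ are admissible by the two versions of (\ref{schw}) for the entries of $h_k^{1/2}K_k^\top X$, followed by the last inequality in (\ref{theta}). Hence, for columns of finite matrices,
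\begin{equation}\label{contr}
\sum_kc_k\|V_kX\|_k^2\le\theta\|X\|^2 .
\end{equation}

\textit{Step 4. The minimizer is Gaussian.} Consider the column
\begin{equation*}
P=AD\rho-B\rho D=\alpha(D\rho-\rho D)+\tfrac12(R^\top\rho+\rho R^\top).
\end{equation*}
Its entries are of trace class because the energy is finite, and the Weyl relations give
\begin{equation}\label{stein}
\Tr PW(z)=-i(\nabla+\alpha z)\phi_\rho(z).
\end{equation}
In particular $\Tr P=0$. Define $P_k$ likewise from $\rho_k$ and $\alpha_k$. Substituting $\phi_{\rho_k}(z)=\phi_\rho(K_kz)\exp(-\frac12z^\top\mu_kz)$ into the formula (\ref{stein}) for $P_k$, we find
\begin{equation}\label{fwd}
P_k=K_k^\top\Phi_k[P]=V_kP .
\end{equation}

Next, $P_{ij}=(p_jA-p_iB)D_{ij}$ and $(\log A-\log B)D=hR^\top$. Therefore
\begin{equation*}
\Xi_{ij}:=L(p_jA,p_iB)^{-1}P_{ij}=h(R^\top)_{ij}+(\ell_i-\ell_j)D_{ij},
\end{equation*}
and similarly at the outputs. We have $L(p_{kj}A_k,p_{ki}B_k)\le\mathrm{const}\cdot L(p_{ki},p_{kj})$ and $L(p,q)\le(p+q)/2$. So the finite energy of $\rho_k$ and (\ref{fisher}) imply $\|P_k\|_k<\infty$.

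Put $\xi(Y)=\sum_{i,j}\overline{\Xi_{ij}}\,Y_{ij}=h\Tr YR^\top-d_\rho(Y)$, and define $\xi_k$ similarly. The channel $\Phi_k$ multiplies first moments by $K_k^\top$. Hence (\ref{EL}) and the definition of $Q$ say that $\xi(Y)=\sum_kc_kK_k\xi_k(\Phi_k[Y])$ for finite matrices $Y$. Also $\xi_k(\rho_k)=0$, since $\rho_k$ is diagonal and has zero mean. Thus, for columns of finite matrices,
\begin{equation}\label{back}
\langle P,X\rangle=\sum_kc_k\langle P_k,V_kX\rangle_k .
\end{equation}

Let $X_n=\Pi_nP\Pi_n$, where $\Pi_n$ projects onto the first $n$ eigenvectors of $\rho$. Then $\langle P,X_n\rangle=\|X_n\|^2\uparrow\|P\|^2$. By (\ref{back}), the Cauchy--Schwarz inequality and (\ref{contr}),
\begin{equation*}
\|P\|^2\le\theta\sum_kc_k\|P_k\|_k^2<\infty .
\end{equation*}
On the other hand, $X_n\to P$ in the trace norm. By (\ref{fwd}), (\ref{contr}) and Fatou's lemma,
\begin{equation*}
\sum_kc_k\|P_k\|_k^2\le\theta\|P\|^2 .
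\end{equation*}
Since $\theta<1$, it follows that $P=0$. Then (\ref{stein}) gives $\phi_\rho(z)=\exp(-\frac12z^\top\alpha z)$. $\square$

\section{One Gaussian state for all Gaussian channels}

For a Gaussian channel $\Phi$ write $H_\Phi(\gamma)=H(\Phi[\sigma_\gamma])=H(K^\top\gamma K+\mu)$. We shall use the following observation.

\medskip\noindent
$(*)$ \textit{If $H(\gamma)\ge S\ge0$, there is a covariance matrix $\gamma'\le\gamma$ with $H(\gamma')=S$. It satisfies $H_\Phi(\gamma')\le H_\Phi(\gamma)$ for all $\Phi$.}

\medskip\noindent
To obtain $\gamma'$, lower the symplectic eigenvalues of $\gamma$ continuously towards $\frac12$, keeping the normal modes fixed. The second assertion is the monotonicity of (\ref{ent}).

\begin{proposition}\label{P2}
Let $\rho$ be a state of finite energy with covariance matrix $\alpha$. There is a covariance matrix $\gamma\le\alpha$ such that $H(\sigma_\gamma)=H(\rho)$ and
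\begin{equation*}
H(\Phi[\sigma_\gamma])\le H(\Phi[\rho])\qquad\text{for every Gaussian channel }\Phi .
\end{equation*}
More generally, let $\{\pi_x,\rho_x\}$ be a finite ensemble of states of finite energy, and let $\alpha$ be the average of their covariance matrices. Then there is a covariance matrix $\gamma\le\alpha$ such that, for every Gaussian channel $\Phi$,
\begin{equation}\label{repl}
H(\gamma)=\sum_x\pi_xH(\rho_x),\qquad H_\Phi(\gamma)\le\sum_x\pi_xH(\Phi[\rho_x]).
\end{equation}
\end{proposition}

\textit{Proof.} We may assume that each $\rho_x$ has zero mean. Denote the right sides in (\ref{repl}) by $S$ and $S_\Phi$. First take finitely many noisy channels $\Phi_1,\dots,\Phi_m$. For a positive integer $n$ consider the function of a covariance matrix
\begin{equation*}
J_n(\gamma)=e^{n(S-H(\gamma))}+\sum_{k=1}^me^{n(H_{\Phi_k}(\gamma)-S_{\Phi_k})}+\Sp e^{n(\gamma-\alpha)} .
\end{equation*}
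It is continuous and tends to infinity with $\|\gamma\|$, so it has a minimizer $\gamma_n$.

This minimizer is nondegenerate. Otherwise, passing to $(1+t)\gamma_n$ with small $t>0$ would raise $H$, and lower the first term, by an amount of order $t\log(1/t)$. The other terms would change only by $O(t)$, because the output covariance matrices are nondegenerate.

The gradient of $J_n$ therefore vanishes at $\gamma_n$. Let $\lambda,\lambda_1,\dots,\lambda_m>0$ be the values there of the first $m+1$ terms of $J_n$. Put $h=h(\gamma_n)$ and $h_k=h(K_k^\top\gamma_nK_k+\mu_k)$. By (\ref{h}),
\begin{equation*}
\lambda h-\sum_k\lambda_kK_kh_kK_k^\top=2e^{n(\gamma_n-\alpha)}>0 .
\end{equation*}
So Proposition \ref{P1} applies with the reference state $\sigma_{\gamma_n}$ and $c_k=\lambda_k/\lambda$. Write (\ref{BL}) for each $\rho_x$ by means of (\ref{rel}), and average over $x$. This gives
\begin{equation*}
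\lambda\bigl(S-H(\gamma_n)\bigr)+\sum_k\lambda_k\bigl(H_{\Phi_k}(\gamma_n)-S_{\Phi_k}\bigr)+\Sp(\gamma_n-\alpha)e^{n(\gamma_n-\alpha)}\le0 .
\end{equation*}
The left side has the form $\sum_{l=1}^ru_le^{nu_l}$ with $r=1+m+2s$. Here the numbers $u_l$ are $S-H(\gamma_n)$, the differences $H_{\Phi_k}(\gamma_n)-S_{\Phi_k}$, and the eigenvalues of $\gamma_n-\alpha$. Since $ue^{nu}\ge\max(u,-1/n)$ for all real $u$, every $u_l$ is at most $r/n$.

The sequence $\gamma_n$ is thus bounded. Any limit point satisfies $\gamma\le\alpha$, $H(\gamma)\ge S$ and $H_{\Phi_k}(\gamma)\le S_{\Phi_k}$ for all $k$. By $(*)$ we can arrange that $H(\gamma)=S$.

We have shown that the compact sets
\begin{equation*}
\{\gamma:\ \tfrac i2\Delta\le\gamma\le\alpha,\ H(\gamma)=S,\ H_\Phi(\gamma)\le S_\Phi\},
\end{equation*}
indexed by the noisy channels $\Phi$, have the finite intersection property. Hence they have a common point $\gamma$. For an arbitrary Gaussian channel $\Phi$, apply the inequality to $\mathcal N_\delta\Phi$ and let $\delta\to0$. $\square$

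\medskip
If we drop the covariance bound, the Gaussian state can be chosen to share the symmetries of a given family of channels. A related symmetrization of pure states, by geometric means, is used in \cite{ga}.

\begin{lemma}\label{L3}
Let $\mathcal F$ be a family of Gaussian channels and $\mathcal O$ a group of orthogonal symplectic matrices such that $H_\Phi(O^\top\gamma O)=H_\Phi(\gamma)$ for all $\gamma$, $\Phi\in\mathcal F$ and $O\in\mathcal O$. For every state $\rho$ of finite energy there is an $\mathcal O$-invariant covariance matrix $\gamma$ with $H(\gamma)=H(\rho)$ and $H_\Phi(\gamma)\le H(\Phi[\rho])$ for all $\Phi\in\mathcal F$.
\end{lemma}

\textit{Proof.} The set $\mathcal C$ of covariance matrices satisfying the last two conditions is closed and $\mathcal O$-invariant, and it is nonempty by Proposition \ref{P2}. The function $\Sp\gamma$ attains its minimum on $\mathcal C$. Suppose that $\gamma_1\ne\gamma_2$ are minimizers, and let $\bar\gamma$ be their midpoint. Proposition \ref{P2}, applied to $\sigma_{\gamma_1},\sigma_{\gamma_2}$ with equal weights, gives $\gamma\in\mathcal C$ with $\gamma\le\bar\gamma$. By strict concavity $H(\bar\gamma)>H(\gamma)$. Hence $\gamma\neq\bar\gamma$ and $\Sp\gamma<\Sp\bar\gamma$, a contradiction. So the minimizer is unique, and therefore invariant. $\square$

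\section{The minimal entropy gain at fixed input entropy}

To pass to states of infinite energy, put
\begin{equation}\label{filter}
M_t=(2\pi)^{-s}\int e^{-|z|^2/2}W(tz)\,d^{2s}z,\qquad\rho^{(t)}=\frac{M_t\rho M_t}{\Tr M_t\rho M_t},\qquad0<t<1 .
\end{equation}
By the inversion formula for characteristic functions, $M_t$ is a positive multiple of the thermal state with covariance matrix $t^{-2}I$. So $\rho^{(t)}$ has finite energy. As $t\to0$ we have $M_t\to I$ strongly, and hence $\rho^{(t)}\to\rho$ in the trace norm. The energies need not stay bounded, but the entropies still converge.

\begin{lemma}\label{L4}
If $\Phi$ is a Gaussian channel and $H(\Phi[\rho])<\infty$, then $H(\Phi[\rho^{(t)}])\to H(\Phi[\rho])$ as $t\to0$.
\end{lemma}

We defer the proof to the Appendix. Note that $\Phi$ may be the identity channel or a partial trace.

\begin{proposition}\label{P3}
Let $\rho$ be any state of finite entropy, $\Phi_1,\dots,\Phi_m$ Gaussian channels, and $\varepsilon>0$. There is a Gaussian state $\sigma$ with $H(\sigma)=H(\rho)$ and $H(\Phi_k[\sigma])\le H(\Phi_k[\rho])+\varepsilon$ for all $k$. In particular, for every Gaussian channel and every $S\ge0$,
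\begin{equation}\label{main}
G(\Phi;S)=\inf\bigl\{H(K^\top\gamma K+\mu)-H(\gamma):\ \gamma\ge\tfrac i2\Delta,\ H(\gamma)=S\bigr\}.
\end{equation}
This function is convex in $S$, and for any two Gaussian channels
\begin{equation}\label{add}
G(\Phi\otimes\Psi;S)=\inf_{S_1+S_2=S}\bigl(G(\Phi;S_1)+G(\Psi;S_2)\bigr).
\end{equation}
\end{proposition}

\textbf{Remarks.} 1. Let $K$ be invertible. By \cite{hol}, $G(\Phi;S)\ge\log|\det K|$, and the gain on thermal states tends to this bound as their entropy grows. So the convex function $G(\Phi;S)$ is nonincreasing, and $\log|\det K|$ is its limit as $S\to\infty$.

2. Suppose that $\gamma$ and $\gamma'=K^\top\gamma K+\mu$ are nondegenerate and that $Kh(\gamma')K^\top=\lambda h(\gamma)$ for some $\lambda>0$. Then $\gamma$ attains the infimum in (\ref{main}) for $S=H(\gamma)$. This follows from Proposition \ref{P1} with $m=1$ and $c_1=1/\lambda$, for which $Q=0$.

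\medskip
\textit{Proof.} We may discard the channels with $H(\Phi_k[\rho])=\infty$. Fix a thermal state $\tau$ with $H(\tau)=H(\rho)+1$, and then $0<\delta<1$ with $\delta H(\Phi_k[\tau])<\varepsilon/2$ for all $k$. Consider the ensemble of $\rho^{(t)}$ and $\tau$ with weights $1-\delta$ and $\delta$. By Lemma \ref{L4}, for small $t$ its average entropy is at least $H(\rho)$, and its average output entropies are at most $H(\Phi_k[\rho])+\varepsilon$. Proposition \ref{P2} and $(*)$ give the first assertion, and (\ref{main}) follows.

Convexity follows from (\ref{main}) and from Proposition \ref{P2} for ensembles of two Gaussian states. In (\ref{add}), product inputs give the inequality $\le$. For the converse, apply Lemma \ref{L3} to a Gaussian input of $\Phi\otimes\Psi$ with the group $\{I\oplus I,\ I\oplus(-I)\}$. An invariant covariance matrix is block diagonal, so it describes a product state. $\square$

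\medskip
\textbf{Example.} The finite family in Proposition \ref{P3} cannot be replaced by the family of all Gaussian channels, however large $\varepsilon$ is. Consider one mode, and let $\Phi_t$ add classical Gaussian noise of variance $t$ to the momentum. This multiplies the kernel $\rho(q,q')$ by $\exp(-t(q-q')^2/2)$. For every Gaussian state $\sigma$ we have $H(\Phi_t[\sigma])=\frac12\log t+O(1)$ as $t\to\infty$.

For a pure input with position density $u$, the output has the same nonzero spectrum as $\Omega_t(u)=\int u(q)|\zeta_q\rangle\langle\zeta_q|\,dq$, where $\zeta_q$ is the coherent vector of amplitude $q\sqrt t$. Let $u_n$ be the centered normal density of variance $v_n=\exp(-2^n)$. By (\ref{ent}), $H(\Omega_t(u_n))\le1+\frac12\log(\frac14+tv_n)$. Let $\rho$ be the pure state with wave function $(\sum_{n\ge1}2^{-n}u_n)^{1/2}$. The entropy of a mixture exceeds the average entropy by at most the entropy of the weights, so
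\begin{equation*}
H(\Phi_t[\rho])-\tfrac12\log t\le1+2\log2+\frac12\sum_{n\ge1}2^{-n}\log\Bigl(\frac1{4t}+v_n\Bigr)\longrightarrow-\infty .
\end{equation*}
Thus $H(\Phi_t[\sigma])-H(\Phi_t[\rho])\to+\infty$ for each Gaussian $\sigma$. In particular, Proposition \ref{P2} does not extend to all states of finite entropy.

\medskip
In symmetric cases the bound is explicit. The \textit{entropy photon number} of an $s$-mode state is $N(\rho)=g^{-1}(H(\rho)/s)$.

\begin{proposition}\label{P4}
Let $\Phi$ be a Gaussian channel from $n$ systems of $s$ modes to one such system, with $K^\top=(k_1\Lambda_1,\dots,k_n\Lambda_n)$ and $\mu=\nu I$. Here the $k_j$ are real, and each $\Lambda_j$ is either the identity or the reversal of all $s$ momenta. Then for all states $\rho_j$ of finite entropy
\begin{equation}\label{epni}
N(\Phi[\rho_1\otimes\dots\otimes\rho_n])+\tfrac12\ge\sum_{j=1}^nk_j^2\bigl(N(\rho_j)+\tfrac12\bigr)+\nu .
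\end{equation}
Equality holds when each $\rho_j$ is Gaussian with a scalar covariance matrix.
\end{proposition}

\textbf{Remark.} For a beam splitter, (\ref{epni}) is the inequality of \cite{oai} without the finite energy assumption. For a two-input amplifier of gain $\kappa$ it bounds the output photon number below by $\kappa N(\rho_1)+(\kappa-1)(N(\rho_2)+1)$. For $n=1$ it gives
\begin{equation*}
G(\Phi;S)=s\,g\Bigl(k_1^2\bigl(g^{-1}(S/s)+\tfrac12\bigr)+\nu-\tfrac12\Bigr)-S .
\end{equation*}
This covers tensor powers of all one-mode gauge-covariant and contravariant channels, including the amplifiers left open in \cite{oai,bm}.

\medskip
\textit{Proof.} The approximation (\ref{filter}) preserves product states, so by Lemma \ref{L4} we may assume finite energy. Let $\mathcal F$ consist of $\Phi$ and the $n$ partial traces onto the individual systems. Let $\mathcal O$ consist of the matrices $O=\bigoplus_j\Lambda_jU\Lambda_j$, with $U$ orthogonal and symplectic on $s$ modes. Since $OK=KU$, Lemma \ref{L3} applies. It gives an invariant Gaussian state $\sigma$ whose output entropy is at most that of $\bigotimes_j\rho_j$, and whose marginals $\sigma_j$ satisfy $H(\sigma_j)\le H(\rho_j)$. By subadditivity,
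\begin{equation*}
\sum_jH(\rho_j)=H(\sigma)\le\sum_jH(\sigma_j)\le\sum_jH(\rho_j).
\end{equation*}
Hence $\sigma=\bigotimes_j\sigma_j$ and $H(\sigma_j)=H(\rho_j)$. The matrices $U$ act transitively on the unit sphere, so by invariance the covariance matrix of $\sigma_j$ is scalar. It is therefore $(N(\rho_j)+\frac12)I$. The covariance matrix of $\Phi[\sigma]$ is then $I$ times the right side of (\ref{epni}). $\square$

\section{Closing remarks}

For invertible $K$, the minimal entropy gain at large input entropy depends only on the change of phase space volume. At finite input entropy it also depends on the noise, and (\ref{main}) reduces this dependence to a finite-dimensional problem. Treating several channels at once is what allows a statement about one input to give inequalities for independent inputs, since independence is itself a condition on the entropies of Gaussian outputs.

We have not described all minimizers in (\ref{GS}); the identity channel shows that they need not be Gaussian. We also leave open whether $\varepsilon$ can be taken to be zero in Proposition \ref{P3} for a state of infinite energy and a finite family of channels. Neither question affects the value of $G(\Phi;S)$.

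\section{Appendix}

\textit{Proof} of Lemma \ref{L1}. We follow \cite{oai}, except that a conformal mapping argument is replaced by an iteration.

Admissibility can be checked on finite submatrices, so let $V$ be finite. By duality, (\ref{adm}) is equivalent to
\begin{equation*}
\sum_\kappa w(\kappa)|(V^*Y)_\kappa|^2\le\sum_\nu w(\nu)|Y_\nu|^2\qquad\text{for all }Y.
\end{equation*}
Thus the admissible functions form a convex cone, and so do their reciprocals. Both cones are closed under positive pointwise limits. Suppose also that $w_l$ are admissible, $u_l,v_l$ are constants, and a positive function $w$ satisfies
\begin{equation}\label{short}
w|\xi|^2=\min_{\eta\in\mathbb C}\sum_lw_l|u_l\xi+v_l\eta|^2,\qquad\xi\in\mathbb C .
\end{equation}
Then $w$ is admissible. To see this, let $Y'_\nu$ be the minimizing $\eta$ for $\xi=Y_\nu$, and use $(V^*Y')_\kappa$ as a trial value for $\xi=(V^*Y)_\kappa$.

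Put $m=L(a,b)L(c,d)$, $x=\frac12\log(a/b)$, $y=\frac12\log(c/d)$, and
\begin{equation*}
\beta(x)=x\coth x,\qquad r(x)=(x/\sinh x)^2=\beta(x)^2-x^2 .
\end{equation*}
The four given functions are $w_\pm=m(\beta(x)\pm x)$ and $w'_\pm=m(\beta(y)\pm y)$. The identities
\begin{equation*}
\frac1m=\int_0^1\frac{dt}{tw_++(1-t)w_-},\qquad mr(x)=\int_0^1\frac{dt}{t/w_++(1-t)/w_-}
\end{equation*}
show that $m$ and $mr(x)$ are admissible. So is $mr(y)$, in the same way.

Regard $\beta$ as a function of $r\in(0,1]$, and let $f=-d\beta/dr$. From $dr/dx=2r(1-\beta)/x$ and $d\beta/dx=(\beta-r)/x$ we obtain
\begin{equation*}
f(r)=\frac1{2r}\Bigl(1+\frac{1-r}{\beta-1}\Bigr),
\end{equation*}
which is continuous on $(0,1]$ with $f(1)=1$. Equivalently, $f=\mathcal Tf$, where
\begin{equation*}
\mathcal Tf(r)=\frac1{2r}+\frac1{2r\bar f(r)},\qquad\bar f(r)=\int_0^1f(1-t+tr)\,dt .
\end{equation*}
On each interval $[\delta,1]$ the map $\mathcal T$ preserves the continuous functions that are at least $\frac12$. On these it contracts the distance $\sup|\log f_1-\log f_2|$ by the factor $\frac23$, because the derivative of $\log(1+1/u)$ with respect to $\log u$ is $-1/(1+u)$. Hence $f_n=\mathcal T^n1\to f$ locally uniformly on $(0,1]$.

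Each $f_n$ is a Stieltjes function on $(0,\infty)$, that is, it has the form $c_0+\int_{[0,\infty)}(r+u)^{-1}d\lambda(u)$ with $c_0\ge0$ and a positive measure $\lambda$. Indeed, this class is a convex cone containing $1$ and $1/r$, and it is preserved by $f\mapsto\bar f$. Its nonzero elements are also preserved by $f\mapsto1/(rf)$ \cite[Theorems 6.2 and 7.3]{ssv}. With $r_t=tr(x)+(1-t)r(y)$ we have
\begin{equation*}
\frac{f_n(r_t)}m=\frac{c_0}m+\int\frac{d\lambda(u)}{mr_t+mu},
\end{equation*}
which is the reciprocal of an admissible function. Integrating over $t$ and letting $n\to\infty$, we see that $w_0=m/\int_0^1f(r_t)\,dt$ is admissible. For $x^2\ne y^2$,
\begin{equation*}
\frac{w_0}m=\frac{r(y)-r(x)}{\beta(x)-\beta(y)},\qquad\beta(x)+\beta(y)+\frac{w_0}m=\frac{x^2-y^2}{\beta(x)-\beta(y)} .
\end{equation*}
Finally, apply (\ref{short}) to $(w_++w'_-)|\xi-\eta|^2+(w_-+w'_+)|\xi+\eta|^2+2w_0|\eta|^2$. The resulting admissible function is
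\begin{align*}
2m\Bigl(\beta(x)+\beta(y)-\frac{(x-y)^2}{\beta(x)+\beta(y)+w_0/m}\Bigr)&=4m\,\frac{y\beta(x)+x\beta(y)}{x+y}\\
&=4L(ac,bd).
\end{align*}
The identity extends to $x^2=y^2$ by continuity. $\square$

\medskip
\textit{Proof} of Lemma \ref{L2}. Order the $p_i$ decreasingly. The eigenvalues of $RR^\top$ grow like $i^{1/s}$, so finite energy implies $\sum_ip_ii^{1/s}<\infty$. Treating the cases $p_i\ge i^{-3}$ and $p_i<i^{-3}$ separately, we get $\sum_ip_i\ell_i^2<\infty$. Since $Y=\tau^{1/2}C\tau^{1/2}$ with $\|C\|\le1$, we have $\sum_j|Y_{ji}|^2/p_j\le p_i$. Therefore
\begin{equation*}
\sum_{i,j}(1+\ell_i)|D_{ij}||Y_{ji}|\le\Bigl(\sum_{i,j}p_j|D_{ij}|^2\Bigr)^{1/2}\Bigl(\sum_ip_i(1+\ell_i)^2\Bigr)^{1/2}<\infty .
\end{equation*}
As $|D_{ij}||Y_{ji}|$ is symmetric in $i,j$, both series converge absolutely.

Put $\ell=-\log\tau\ge0$. The operators $\ell Y^{1/2}$ and $D_aY^{1/2}$ are Hilbert--Schmidt. Expanding the square in the Hilbert--Schmidt norm gives
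\begin{equation*}
\|\ell^{1/2}U_{tz}Y^{1/2}\|_2^2\ge\|\ell^{1/2}Y^{1/2}\|_2^2+2\,\mathrm{Re}\,\langle\ell Y^{1/2},(U_{tz}-I)Y^{1/2}\rangle_2 ,
\end{equation*}
and this also holds when the left side is infinite. By Stone's theorem, $(U_{tz}-I)Y^{1/2}=-t\,z^\top DY^{1/2}+o(|t|)$ in the same norm. The coefficient of $t$ is thus $-2\,\mathrm{Re}\sum_{i,j}\ell_i\,z^\top D_{ij}Y_{ji}$. It equals $z^\top d_\tau(Y)$ because $\overline{D_{ij}}=-D_{ji}$. This proves (\ref{der}).

Now assume (\ref{shift}). Then $\Tr T_{tz}[\tau]\ell=\Tr\tau\ell+O(t^2)$, while $d_\tau(\tau)=0$. So (\ref{der}) for $\tau-Y$ is the reverse of (\ref{der}) for $Y$, and equality holds. Furthermore,
\begin{equation*}
\sum_{i,j}(p_j-p_i)(\ell_i-\ell_j)|(U_{tz})_{ij}|^2=H(T_{tz}[\tau]\|\tau)+H(T_{-tz}[\tau]\|\tau)\le t^2|z|^2/\delta .
\end{equation*}
The coefficients on the left are $L(p_i,p_j)(\ell_i-\ell_j)^2\ge0$. Divide by $t^2$, apply Fatou's lemma as $t\to0$, and sum over the coordinate vectors $z$. This gives (\ref{fisher}). $\square$

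\medskip
\textit{Proof} of Lemma \ref{L4}. We bound the eigenvalues of $\Phi[\rho^{(t)}]$ by one sequence of finite entropy. Below, $C$ denotes constants independent of $t$, for small $t$.

Every Gaussian channel has a dilation $\Phi[\rho]=\Tr_E\Omega$ with $\Omega=U(\rho\otimes|0\rangle\langle0|)U^*$. Here $|0\rangle$ is the vacuum of finitely many additional modes, and the unitary $U$ implements a linear symplectic map onto the output and an environment $E$ \cite{cegh,book}. Let $\tilde M_t$ be the operator (\ref{filter}) for the input together with the additional modes. It factorizes over the modes, and $|0\rangle$ is an eigenvector of the additional factor. So $\Phi[\rho^{(t)}]$ is the normalization of $\Tr_EX_t\Omega X_t^*$, where $X_t=U\tilde M_tU^*$, and the normalizing factor tends to $1$. A linear change of variables gives
\begin{equation*}
X_t=\iint\chi(x,y)\,W'(tx)\otimes W_E(ty)\,dx\,dy,
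\end{equation*}
where $\chi$ is a nondegenerate normal density that does not depend on $t$.

Expand $\chi$ in products of Hermite functions of $x$ and of $y$, listed by total degree. The coefficients decrease faster than any power, and the $L^1$ norms of the Hermite functions grow at most polynomially. Hence $\chi=\sum_{n\ge1}a_nu_n(x)v_n(y)$ with $\|u_n\|_1=\|v_n\|_1=1$ and $|a_n|\le Cn^{-4}$. It follows that $X_t=\sum_na_nA_n\otimes B_n$, where the operators $A_n,B_n$ depend on $t$ but have norm at most $1$. By the Cauchy--Schwarz inequality,
\begin{equation*}
X_t\Omega X_t^*\le\Bigl(\sum_n|a_n|\Bigr)\sum_n|a_n|(A_n\otimes B_n)\Omega(A_n\otimes B_n)^* .
\end{equation*}
Take the partial trace and use $B_n^*B_n\le I$. We obtain
\begin{equation*}
\Phi[\rho^{(t)}]\le C\sum_nn^{-4}A_n\Phi[\rho]A_n^*=C\,V_t\,(\Theta\otimes\Phi[\rho])\,V_t^* ,
\end{equation*}
where $\Theta=\mathrm{diag}(n^{-2})$ and $V_t$ is the row $(n^{-1}A_n)_{n\ge1}$, so that $\|V_t\|^2\le\sum_nn^{-2}$.

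By the minimax principle, the $j$-th largest eigenvalue of $\Phi[\rho^{(t)}]$ is at most $Cq_j$, where $q_1\ge q_2\ge\dots$ are the eigenvalues of $\Theta\otimes\Phi[\rho]$. Both $\sum_jq_j$ and $-\sum_jq_j\log q_j$ are finite, since $H(\Phi[\rho])<\infty$. The function $-x\log x$ increases on $[0,1/e]$, and each eigenvalue of $\Phi[\rho^{(t)}]$ tends to the corresponding eigenvalue of $\Phi[\rho]$. The lemma follows by dominated convergence. $\square$

\end{document}
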